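\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\K}{{\sf K}}
\newcommand{\fq}{\F_q}
\newcommand{\sm}{V_{\rm sm}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Smooth points of singular complete intersections]{Stepanov's
method in higher dimension and smooth rational points of singular
complete intersections over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V\subset\Pp^n$ be a complete intersection of multidegree
$(d_1,\dots,d_{n-r})$ over a finite field $\fq$. When $V$ is singular
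in small codimension, the known conditions on $q$ which guarantee a
smooth $\fq$--rational point are exponential in the number of
equations. We prove that $q\ge(3n)^{77}$ suffices, in every
characteristic, if $\sum d_i\le n$ and $V$ has canonical
singularities. For arbitrary degrees and $\dim V\ge n/2$ we obtain a
quasi--polynomial bound. Both results come from a theorem on
arbitrary absolutely irreducible varieties, in which the degree is
replaced by the largest normalized multiplicity of a hypersurface
section at a general point. Its proof is a version of Stepanov's
method on $V\times V$, and uses neither smooth linear sections nor
the Weil conjectures. We end with examples and an application to
systems of quadratic forms.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite field $\fq$ of characteristic $p$ and an algebraic
closure $k$ of $\fq$. For a variety $V\subset\Pp^n$ defined over
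$\fq$, we write $\sm$ for its smooth locus and $V(\fq)$ for its set
of rational points. We put $p_r:=|\Pp^r(\fq)|$.

Suppose that $V$ is an ideal--theoretic complete intersection of
dimension $r\ge1$, defined by forms of degrees
$d_1,\dots,d_{n-r}\ge2$, and set
$$\delta:=d_1\cdots d_{n-r},\qquad D:=\sum_{i=1}^{n-r}(d_i-1).$$
We ask how large $q$ must be for $\sm(\fq)$ to be nonempty. If
$\sum d_i\le n$, the Chevalley--Warning theorem gives a rational
point for every $q$, as does Esnault's theorem \cite{Esnault03} for
smooth Fano varieties. On a singular $V$ that point may be singular,
whereas applications to $p$--adic equations need a smooth one (see,
e.g., \cite{Wooley08}, \cite{HB10}).

Smooth points are usually obtained from estimates of Lang--Weil type
(\cite{LaWe54}, \cite{CaMa06}). Let $s$ be the dimension of the
singular locus of $V$. Building on the work of P. Deligne
\cite{Deligne74}, C. Hooley and N. Katz \cite{Hooley91} proved that
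$|V(\fq)|-p_r=\mathcal O(q^{(r+s+1)/2})$. S. Ghorpade and G. Lachaud
\cite{GhLa02} made this explicit, in the form
\begin{equation}\label{eq:GL}
\big||V(\fq)|-p_r\big|\le b'_{r-s-1}\,q^{(r+s+1)/2}+C\,q^{(r+s)/2}.
\end{equation}
Here $b'_{r-s-1}$ is the primitive Betti number of a smooth linear
section of $V$ of dimension $r-s-1$, and $C$ is exponential in $n$.

A. Cafure, G. Matera and M. Privitelli \cite{CaMaPr15} removed the
exponential dependence on $n$ for a fixed multidegree, by means of an
effective Bertini theorem (see also \cite{MaPePr16}). They showed
that $\sm(\fq)$ is nonempty if
\begin{equation}\label{eq:CMP}
q>2(D+2)^2\delta^2\ \ (s\le r-2),\quad\text{or}\quad
q>3D(D+2)^2\delta\ \ (s\le r-3).
\end{equation}

One exponential remains, since $\delta\ge2^{n-r}$. For a normal
intersection of $t$ quadrics in $\Pp^{2t}$, condition (\ref{eq:CMP})
requires $q>4^t$. As far as we know, all the available results for
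bounded $r-s$ share this feature. It is inherent in the reduction to
a smooth linear section, whose degree is again $\delta$.

\subsection{Our contributions}
We show that the power of $\delta$ can be removed when the
singularities are mild, even if they occur in codimension $2$. A
normal complete intersection has {\em canonical} singularities if
every exceptional divisor over it has nonnegative discrepancy. For
surfaces these are the rational double points. Our first result is a
Chevalley--Warning theorem for smooth points (see Section
\ref{sec:existence} for the proofs of the statements in this
introduction).

\begin{theorem}\label{th:fano}
Let $V\subset\Pp^n$ be a complete intersection over $\fq$ of
dimension $r$, with canonical singularities and $\sum d_i\le n$. If
$q\ge(3n)^{77}$, then $V$ has a smooth $\fq$--rational point. More
precisely,
$$|\sm(\fq)|\ge\Big(\frac{q}{200\,n^9}\Big)^r.$$
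\end{theorem}

For varieties of large dimension we can drop the condition on the
degrees, at the price of a quasi--polynomial bound.

\begin{theorem}\label{th:large}
Let $V\subset\Pp^n$ be a complete intersection over $\fq$ of
dimension $r\ge n/2$. Suppose that, for each $j\ge1$, the set of
points of $V$ where the Jacobian matrix has rank at most $n-r-j$ is
empty or has codimension greater than $j$ in $V$. This holds if $V$
has canonical singularities. If
$q\ge(2D+1)^{84\lceil\log_2(n+1)\rceil}$, then $V$ has a smooth
$\fq$--rational point.
\end{theorem}

Both theorems follow from a result on arbitrary varieties. The {\em
width} $w(V)$ of an irreducible variety $V\subset\Pp^n$ is the
supremum of $\mult_\xi(f)/\deg f$, where $\xi$ is the generic point
of $V$ and $f$ runs through the forms, over the field of definition
of $\xi$, which do not vanish on $V$. This invariant comes from the
theory of local positivity (see \cite{AmIt20}, \cite{FuLo25}). It is
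at most $\deg V$, and it can be exponentially smaller.

\begin{theorem}\label{th:general}
Let $V\subset\Pp^n$ be an absolutely irreducible variety over $\fq$
of dimension $r\ge1$. Suppose that $n-r$ forms of degrees
$d_1,\dots,d_{n-r}$ vanish on $V$ and have linearly independent
gradients at some point of $V$, and that $D:=\sum(d_i-1)\ge1$. Let
$w\ge w(V)$ be an integer. If
$$q\ge10^{15}(n+D)^{14}w^9,$$
then $|\sm(\fq)|\ge\big(q/(50r^2w)\big)^r$. In particular, this
conclusion holds if $q$ satisfies the same inequality and two general
points of $V$ lie on an irreducible curve in $V$ of degree at most
$w$, defined over $k$.
\end{theorem}

The proof belongs to the method of S. Stepanov \cite{Stepanov69}, in
the form given by E. Bombieri \cite{Bombieri74}: an auxiliary
polynomial on $V\times V$ is restricted to the graph of Frobenius.
Classically this gives an upper bound for the number of points of a
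curve. A lower bound then follows by passing to a Galois cover, which
costs a factor at least as large as the degree. Here we obtain a
lower bound directly. We construct $r$ polynomials on $V\times V$
whose ratios define curves of very high multiplicity at the diagonal.
We then find a polynomial of slightly smaller degree which they
dominate away from the diagonal. If $V$ had too few rational points,
the graph of Frobenius would stay away from the diagonal, and the
domination would contradict the B\'ezout theorem on a curve. The
first step is a finite version of the duality between effective
divisors and moving curves of \cite{BDPP13}. To bound the width of a
complete intersection we use its jet schemes, whose relation with
canonical singularities is due to M. Musta\c t\u a \cite{Mustata01}
and, in positive characteristic, to S. Ishii and A. Reguera
\cite{IsRe15}.

The exponents have not been optimized, and (\ref{eq:CMP}) remains
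better when there are few equations. On the other hand, the examples
of Section \ref{sec:examples} show that Theorem \ref{th:fano} has the
right shape. The bound on $q$ must grow at least linearly with $n$,
and it must be exponential if ``canonical'' is replaced by
``normal''. Moreover, $|V(\fq)|$ need not be close to $p_r$ in this
range, so the theorem cannot come from an estimate like
(\ref{eq:GL}). We finish with a criterion for a system of quadratic
forms to have a nonsingular zero.

\section{Notation and preliminary results}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:stepanov}, $V$ is a variety as
in Theorem \ref{th:general}, $\delta$ is its degree and
$F_1,\dots,F_{n-r}$ are the given forms. Let $R=\bigoplus R_b$ be the
homogeneous coordinate ring of $V$ over $k$ and let $h(b):=\dim R_b$.
We call the elements of $R_b$ {\em forms}, and we regard the elements
of $R_a\otimes R_b$ as forms $P(X,Y)$ of bidegree $(a,b)$ on
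$V\times V$.

After permuting the coordinates $X_0,\dots,X_n$, we may assume that
the matrix $M:=(\partial F_i/\partial X_j)_{i,\,j>r}$ has nonzero
determinant $J\in R_D$. Then $U:=V\cap\{X_0J\ne0\}$ is a dense open
subset of $\sm$, on which the functions $t_i:=X_i/X_0$ $(1\le i\le r)$
are \'etale coordinates.

\begin{lemma}\label{lem:hilbert}
For $a\ge1$ and $e\ge0$ we have $h(a)\le h(a+e)\le(1+e/a)^nh(a)$.
\end{lemma}
\begin{proof}
The first inequality holds because $R$ is a domain. For the second,
count the standard monomials for a monomial order, which are closed
under taking divisors. Give the weight $\gamma_i+1$ to each pair
$(X^\gamma,i)$ such that $|\gamma|=j$ and $X_iX^\gamma$ is standard.
The total weight equals $(j+1)h(j+1)$ and is at most $(j+n+1)h(j)$.
Hence $h(a+e)/h(a)\le\prod_{i=1}^n(a+e+i)/(a+i)$.
\end{proof}

\subsection{Taylor expansions and the width}
\begin{lemma}\label{lem:taylor}
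There is a homomorphism of $k$--algebras
$T:R\to R[[\tau_1,\dots,\tau_r]]$,
$Tf=\sum_\alpha(T_\alpha f)\tau^\alpha$, such that $T_0$ is the
identity, $TX_0=X_0$, $TX_i=X_i+X_0J^2\tau_i$ for $1\le i\le r$, and
$T_\alpha R_b\subset R_{b+2D|\alpha|}$.
\end{lemma}
\begin{proof}
Put $TX_j=X_j+Jz_j$ for $j>r$, with unknowns $z_j$. Over $R$, the
vector $(F_i(TX))_i$ has the form $JMz+J^2\Psi(\tau,z)$, where each
term of $\Psi$ either is linear in $\tau$ or has degree at least $2$
in $(\tau,z)$. The equation $z=-\mathrm{adj}(M)\Psi(\tau,z)$ has a
unique solution in $R[[\tau]]$ without constant term, and it gives
$F_i(TX)=0$. The series $TX_j$ are homogeneous of degree $1$ if each
$\tau_i$ is given degree $-2D$. Finally, let $f\in I(V)$. The $F_i$
generate $I(V)$ at the generic point, so $gf\in(F_1,\dots,F_{n-r})$
for some $g\notin I(V)$. As $R[[\tau]]$ is a domain, $f(TX)=0$.
\end{proof}

In the chart $X_0=1$, the operator $T_\alpha$ is $J^{2|\alpha|}$
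times the Hasse derivative of order $\alpha$ with respect to
$t_1,\dots,t_r$. Thus, at a point $x$ of $U$ over any extension of
$k$,
\begin{equation}\label{eq:mult}
\mult_xf=\min\{|\alpha|:T_\alpha f(x)\ne0\}.
\end{equation}

Let $\Omega$ be an algebraic closure of $k(V)$ and let
$\xi\in U(\Omega)$ be the generic point. We define
$$\mathcal U(b,m):=\{f\in\Omega\otimes R_b:\mult_\xi f\ge m\},\qquad
u(b,m):=\dim_\Omega\mathcal U(b,m),$$
so that $w(V)=\sup\{m/b:b\ge1,\ u(b,m)>0\}\ge1$. By (\ref{eq:mult}),
$u(b,m)$ is the dimension of the kernel of a matrix with entries in
$R$. Specializing this matrix we obtain two facts. If $u(b,m)>0$,
then at every $x\in U(k)$ some nonzero $f\in R_b$ has multiplicity at
least $m$. Conversely, for each $b$ and all $x$ in a dense open set
depending on $b$,
\begin{equation}\label{eq:width}
\mult_xf\le w(V)\,b\quad\text{for every nonzero }f\in R_b.
\end{equation}

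\subsection{Intersection numbers}\label{sec:intersection}
Let $Z$ be an integral projective scheme of dimension $d$ over an
algebraically closed field. All our divisors are Cartier, and we call
a divisor {\em free} if its line bundle is globally generated. We use
three standard facts.

(A) A product of $d$ free divisors is nonnegative. It does not
decrease if a factor $A$ is replaced by a free divisor $\bar A$ such
that $\bar A-A$ is linearly equivalent to an effective divisor.

(B) If $A$ and $A'$ are free, then Siu's inequality (see
\cite[Theorem 2.2.15]{Lazarsfeld04}) states that
$$h^0\big(N(A-A')\big)\ge\frac{N^d}{d!}\big(A^d-d\,A^{d-1}A'\big)
-\mathcal O(N^{d-1}).$$
This holds in any characteristic. Indeed, for $Y\in|A'|$ and $j\ge0$
we have $h^0(Y,NA-jA')\le h^0(Y,NA)$. Hence the left--hand side is at
least $h^0(NA)-Nh^0(Y,NA)$, and asymptotic Riemann--Roch applies.

(C) If $\pi:Z\to V$ is an iterated blow--up, there is a nonzero form
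$\kappa$ whose product with any section of any $\pi^*\mathcal O(i)$,
$i\ge0$, is a form. It suffices to take a form of large degree which
annihilates the torsion sheaf $\pi_*\mathcal O_Z/\mathcal O_V$. The
same is true for $V_\Omega$ and, with bidegrees, for $V\times V$.

\section{Moving curves with a point of high multiplicity}
\label{sec:curves}

Fix an integer $w\ge w(V)$. In this section and the next one we use
the parameters
\begin{gather*}
\nu:=10(n+D),\qquad \sigma:=\nu^2w,\qquad b:=\nu^4w^2,\qquad b':=b+r,\\
a:=\nu^8w^5,\qquad c:=\nu^{10}w^6,\qquad K:=4rw,\qquad
\varepsilon:=\frac1{2\nu^2w^2}.
\end{gather*}
In the numerical estimates we use $r<n$ and $e^x\le1+2x$ for
$0\le x\le1$.

Our aim is to construct a family of curves through $\xi$, defined by
forms of polynomial degree, whose multiplicity at $\xi$ is at least
$1/(3rw)$ times their degree. We first use the Cartier operator to
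bound asymptotic dimensions by dimensions in a fixed degree.

\begin{lemma}\label{lem:cartier}
Let $N$ be a power of $p$ and let $e,m\ge0$. Then
$$u(Ne,Nm)\le N^ru(e+D,m-r).$$
In particular, $r!\,h(e+D)\ge\delta e^r$.
\end{lemma}
\begin{proof}
We work over $\Omega$ in the chart $X_0=1$, with affine coordinates
$t_1,\dots,t_n$ translated so that $\xi$ is the origin. Let $\Phi$ be
the additive operator on polynomials such that $\Phi(g^Nf)=g\Phi(f)$,
which sends $(t_1\cdots t_n)^{N-1}$ to $1$ and the other monomials
with all exponents less than $N$ to $0$. The map
$f\,dt_1\wedge\dots\wedge dt_n\mapsto\Phi(f)\,dt_1\wedge\dots\wedge dt_n$
is the iterated Cartier operator. It is given by the same rule in
every system of local coordinates (see \cite[\S1.3]{BrKu05}).

We apply this to the local coordinates
$t_1,\dots,t_r,F_1,\dots,F_{n-r}$ of $\A^n$, whose Jacobian
determinant is $J$. Let $f$ be a polynomial of degree at most $Ne$.
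In the local ring at the origin, write
$f/J=\sum t^\alpha F^\beta c_{\alpha\beta}^N$ with
$\alpha\in[0,N)^r$ and $\beta\in[0,N)^{n-r}$. Then
$$f_\alpha:=Jc_{\alpha0}=\Phi\Big(f\prod_{i\le r}t_i^{N-1-\alpha_i}
\prod_{j\le n-r}F_j^{N-1}\Big).$$
This is a polynomial of degree at most
$\big(Ne+(N-1)(r+\sum d_j-n)\big)/N\le e+D$.

On $V$ we have $f/J=\sum_\alpha t^\alpha(f_\alpha/J)^N$, and such a
representation is unique. Hence $f|_V\mapsto(f_\alpha|_V)_\alpha$ is
well defined, injective and semilinear over the perfect field
$\Omega$. The expansions of the $N^r$ summands involve disjoint sets
of monomials. Therefore $\mult_\xi f|_V\ge Nm$ implies
$\mult_\xi f_\alpha|_V\ge m-r$ for all $\alpha$, which proves the
first assertion. For the second, take $m=0$ and let $N\to\infty$.
\end{proof}

Next we choose a multiplicity at which the dimension drops, and we
control the dependence on $\xi$ by a version of Siegel's lemma.

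\begin{lemma}\label{lem:siegel}
There exist $m\ge0$ and a subspace $W\subset R_a\otimes R_b$ such
that the forms $P(\xi,Y)$, $P\in W$, span a subspace of
$\mathcal U(b,m)$ of dimension
$$u'\ge u(b'+D+1,m+\sigma)+0.92\,\varepsilon h(b).$$
\end{lemma}
\begin{proof}
We have $u(b,0)=h(b)$ and $u(b,wb+\sigma)=0$. Since
$wb/\sigma+1\le1/\varepsilon$, there is a multiple $m\le wb$ of
$\sigma$ with
\begin{equation}\label{eq:drop}
u(b,m)\ge u(b,m+\sigma)+\varepsilon h(b).
\end{equation}
Let $W$ be the space of all $P\in R_a\otimes R_b$ with
$P(\xi,Y)\in\mathcal U(b,m)$. Write $P=\sum_jc_j\otimes f_j$, where
$(f_j)$ is a basis of $R_b$. Then $W$ is defined by the equations
$\sum_jc_jT_\alpha f_j=0$ for $|\alpha|<m$, and $h(b)-u(b,m)$ of them
imply the others. Each is an identity between forms of degree at most
$a+3Dwb$. As $3nDwb/a\le\varepsilon/50$, Lemma \ref{lem:hilbert}
gives
$$\dim_kW\ge h(a)h(b)-\big(h(b)-u(b,m)\big)(1+\varepsilon/25)h(a).$$
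On the other hand, some $u'$ of the coordinates $c_j$ determine the
elements of $W$, so $\dim_kW\le u'h(a)$. It follows that
\begin{equation}\label{eq:siegel}
u'\ge u(b,m)-\varepsilon h(b)/25.
\end{equation}
Multiplication by $X_0$ shows that $h(e)-u(e,m+\sigma)$ is
nondecreasing in $e$. Since $n(r+D+1)/b\le\varepsilon/50$, Lemma
\ref{lem:hilbert} yields
$$u(b'+D+1,m+\sigma)\le u(b,m+\sigma)+\varepsilon h(b)/25.$$
Together with (\ref{eq:drop}) and (\ref{eq:siegel}), this proves the
lemma.
\end{proof}

Let $\mathcal I$ be the ideal sheaf of the diagonal of $V\times V$,
generated by the forms $X_iY_j-X_jY_i$. On a blow--up of $V\times V$
we denote by $H_1,H_2$ the pull--backs of the two hyperplane classes.
When $\mathcal I$ becomes invertible we denote by $E$ the divisor
that it defines. Then $H_1+H_2-E$ is free.

\begin{proposition}\label{prop:curves}
There exist $P_1,\dots,P_r\in R_a\otimes R_{b'}$, not all zero, and
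an iterated blow--up $Z$ of $V\times V$ on which $\mathcal I$ and
$(P_1,\dots,P_r)$ become invertible, with the following property. If
$\Xi$ is the divisor defined by $(P_1,\dots,P_r)$, then the free
divisor $\Lambda:=aH_1+b'H_2-\Xi$ satisfies
$$H_1^r\Lambda^{r-1}E\ge\frac{\delta^2(b')^{r-1}}{3rw}.$$
\end{proposition}
\begin{proof}
Take $m$, $W$ and $u'$ as in Lemma \ref{lem:siegel}, and let $W'$ be
the span of $W\cdot(1\otimes R_r)$. Let $Z'$ be the blow--up of the
product of $\mathcal I$ and the base ideal of $W'$, and let $B$ be
the free part of $W'$ on $Z'$. The fiber of $Z'$ over $\xi$, for the
first projection, is a blow--up of $V_\Omega$ and hence is integral.
We first compute on this fiber, where we write $H:=H_2$.

We bound $B^r$ from below by counting initial monomials, as in
\cite{LaMu09}. Center the coordinates $t_1,\dots,t_r$ at $\xi$.
Choose a basis $f_1,\dots,f_{u'}$ of the span of $W(\xi,Y)$ whose
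expansions have distinct lexicographically lowest monomials. The
products $f_i^Nt^\gamma$ with $\gamma\in[0,N)^r$ define sections of
$NB$, and their lowest monomials are distinct. Thus
$h^0(NB)\ge N^ru'$, and
\begin{equation}\label{eq:volB}
B^r\ge r!\,u'.
\end{equation}

Put $\sigma':=\sigma+r$. A section of $N(B-\sigma'E)$ is a section of
$Nb'H$ which vanishes at $\xi$ to order at least $N(m+\sigma')$. By
(C) and Lemma \ref{lem:cartier}, if $N$ is a large power of $p$, then
\begin{align}
h^0\big(N(B-\sigma'E)\big)&\le u\big(N(b'+1),N(m+\sigma')\big)\nonumber\\
&\le N^ru(b'+D+1,m+\sigma).\label{eq:upper}
\end{align}
Now apply (B) with $A:=B+\sigma'(H-E)$ and $A':=\sigma'H$. By (A),
\begin{align*}
A^r&\ge B^r+r\sigma'B^{r-1}(H-E),\\
A^{r-1}H&\le B^{r-1}H+\delta\big((b'+\sigma')^{r-1}-(b')^{r-1}\big).
\end{align*}
Comparing the result with (\ref{eq:upper}), and using (\ref{eq:volB})
and Lemma \ref{lem:siegel}, we obtain
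$$B^{r-1}E\ge\frac{0.92\,\varepsilon\,r!\,h(b)}{r\sigma'}
-\delta\big((b'+\sigma')^{r-1}-(b')^{r-1}\big).$$
By Lemma \ref{lem:cartier},
$r!\,h(b)\ge\delta(b-D)^r\ge0.99\,\delta(b')^r$. We also have
$\sigma'\le1.01\sigma$, $\varepsilon b/\sigma=1/(2w)$ and
$r\sigma/b\le1/(100rw)$. Hence
$$\frac{B^{r-1}E}{\delta(b')^{r-1}}\ge\frac{0.45}{rw}-\frac{0.03}{rw}
\ge\frac1{3rw}.$$
Since $H_1^r$ has degree $\delta$ on the first factor, on $Z'$ we get
$H_1^rB^{r-1}E\ge\delta^2(b')^{r-1}/(3rw)$.

Finally, let $P_1,\dots,P_r$ be general elements of $W'$. As sections
of the free divisor $B$, they have a common zero scheme
$\Sigma\subset Z'$ of dimension at most $r$. Let $Z$ be the blow--up
of $\Sigma$. Then $B-\Lambda$ is the exceptional divisor, so
$B^{r-1}-\Lambda^{r-1}$ is represented by a cycle of dimension $r+1$
lying over $\Sigma$. Its push--forward to $Z'$ is zero. The
projection formula gives $H_1^r\Lambda^{r-1}E=H_1^rB^{r-1}E$, which
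completes the proof.
\end{proof}

\section{Stepanov's method on $V\times V$}\label{sec:stepanov}

Let $\K\supset k$ be an algebraically closed field, complete for a
nontrivial real valuation $v$ which is trivial on $k$. We always
normalize the coordinates of a point of $V(\K)$ so that their least
valuation is $0$. For two such points we put
$$\gamma(x,y):=\min_{i,j}v(x_iy_j-x_jy_i).$$

\subsection{The auxiliary polynomial}
Let $\tilde P_i:=(X_0Y_1-X_1Y_0)^KP_i$ for $1\le i\le r$. These forms
have bidegree $(a+K,\beta)$, where $\beta:=b'+K$.

\begin{proposition}\label{prop:aux}
There exist $N\ge1$ and a nonzero form $Q$ on $V\times V$, of
bidegree $(a_Q,b_Q)$ with
$$a_Q\le2cN,\qquad b_Q\le(\beta-1/2)N,$$
such that, for every $\K$ as above and all $x,y\in V(\K)$,
\begin{equation}\label{eq:aux}
v\big(Q(x,y)\big)+NK\gamma(x,y)\ge N\min_iv\big(\tilde P_i(x,y)\big).
\end{equation}
\end{proposition}
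\begin{proof}
We work on the variety $Z$ of Proposition \ref{prop:curves}, with the
free divisors
$$A:=cH_1+\Lambda+(K-1)H_2,\qquad L:=H_1+H_2-E.$$
We shall apply (B) to $A$ and $KL$. Set
$$\eta:=\frac{H_1^r\Lambda^{r-1}H_2}{\delta^2(b')^{r-1}},\quad
\theta:=\frac{H_1^r\Lambda^{r-1}E}{\delta^2(b')^{r-1}},\quad
\Theta:=\binom{2r-1}{r}c^r(b')^{r-1}\delta^2.$$
Then $\eta\le1$ by (A), and $\theta\ge1/(3rw)$. Keeping a single term
of the multinomial expansion, we get
$$A^{2r}\ge2r\,\Theta\,(K-1)\eta.$$

In the expansion of $A^{2r-1}L$, the term in $H_1^r\Lambda^{r-1}L$
equals $\Theta(\eta-\theta)$, because $H_1^{r+1}=0$. We bound all the
other terms by (A), replacing $\Lambda$ by $aH_1+b'H_2$ and $L$ by
$H_1+H_2$. This replacement turns the distinguished term into
$\Theta$ and $A$ into $(c+a)H_1+(\beta-1)H_2$. Therefore
$A^{2r-1}L\le\Theta(\eta-\theta+\rho)$, where
$$1+\rho=\Big(1+\frac ac\Big)^r\Big(1+\frac{K-1}{b'}\Big)^{r-1}
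\Big(1+\frac{\beta-1}{c+a}\Big).$$
Our parameters satisfy $ra/c+rK/b+\beta/c\le0.011/(rw)$, so
$\rho\le1/(30rw)$. Since $K=4rw$, we conclude that
$$A^{2r}-2r\,A^{2r-1}(KL)\ge2r\,\Theta\big(K(\theta-\rho)-\eta\big)>0.$$
By (B), $N(A-KL)$ has a nonzero section for every large $N$.

Let $\tilde\Xi$ be the divisor on $Z$ defined by
$(\tilde P_1,\dots,\tilde P_r)$. Then $\tilde\Xi-KE$ is effective and
$$A-KL\sim(c+a)H_1+(\beta-1)H_2-(\tilde\Xi-KE).$$
We thus have a nonzero section $Q_0$ of
$N\big((c+a)H_1+(\beta-1)H_2\big)$ such that, locally on $Z$,
\begin{equation}\label{eq:ideals}
Q_0\,\mathcal I^{NK}\mathcal O_Z\subset
(\tilde P_1,\dots,\tilde P_r)^N\mathcal O_Z.
\end{equation}
Let $Q:=\kappa Q_0$, with $\kappa$ as in (C). As $\kappa$ does not
depend on $N$, the bounds on the bidegree hold for large $N$. The
morphism $Z\to V\times V$ is proper and surjective, so $(x,y)$ lifts
to a point of $Z$ over the valuation ring of $\K$. Pulling back
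(\ref{eq:ideals}) along this point gives (\ref{eq:aux}).
\end{proof}

\subsection{Restriction to the graph of Frobenius}
Write $X^q:=(X_0^q,\dots,X_n^q)$. Since $V$ is defined over $\fq$, we
may substitute $X^q$ for $Y$ in a form on $V\times V$. Let
$$Q_\alpha:=\big((1\otimes T_\alpha)Q\big)(X,X^q)\in R,\qquad
\mu:=\inf\{|\alpha|:Q_\alpha\ne0\}.$$

\begin{lemma}\label{lem:zero}
We have $q\mu\le w\,a_Q$.
\end{lemma}
\begin{proof}
Choose $z\in U(k)$ such that $z^q\in U$, the form $Q(X,z^q)$ is
nonzero, and (\ref{eq:width}) holds at $z$ in degree $a_Q$. The
functions $t_i(X)$ and $s_i:=t_i(Y)-t_i(X)^q$ are \'etale coordinates
on $V\times V$ near $(z,z^q)$, and there the graph of Frobenius is
$\{s_1=\dots=s_r=0\}$. If $Q_\alpha=0$ for all $|\alpha|<j$, then $Q$
belongs locally to $(s_1,\dots,s_r)^j$. On $Y=z^q$ we have
$s_i=(t_i(z)-t_i(X))^q$. Hence $Q(X,z^q)$ has multiplicity at least
$qj$ at $z$, and (\ref{eq:width}) gives $qj\le w\,a_Q$.
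\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{th:dense}
If a nonzero form $G\in R_e$ vanishes at every point of $V(\fq)$,
then
$$q\le8rwe+8\cdot10^{14}(n+D)^{14}w^9.$$
\end{theorem}
\begin{proof}
If $\mu\ge N$, Lemma \ref{lem:zero} gives $q\le2cw$ and we are done.
So assume that $\mu<N$. Fix $\alpha$ with $|\alpha|=\mu$ and
$Q_\alpha\ne0$, and put
$$S:=Q_\alpha G^{NK},\qquad g_i:=\tilde P_i(X,X^q).$$
We claim that every $x\in V(\K)$ satisfies
\begin{equation}\label{eq:claim}
v\big(S(x)\big)\ge(N-\mu)\min_iv\big(g_i(x)\big).
\end{equation}

We may assume that $G(x)\ne0$. Put $\gamma:=\gamma(x,x^q)$ and
$\pi:=\min_iv(g_i(x))$. The factor $X_0Y_1-X_1Y_0$ of $\tilde P_i$
shows that $\pi\ge\gamma$. We also have $\gamma\le v(G(x))$. Indeed,
suppose that $\gamma>0$ and scale $x$ so that one coordinate is $1$.
Then $v(x_i^q-x_i)\ge\gamma$ for all $i$, so there are $z_i\in\fq$
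with $v(x_i-z_i)\ge\gamma$. The point $z$ is the reduction of $x$ and
lies in $V(\fq)$. Thus $G(z)=0$ and $v(G(x))\ge\gamma$.

Let $\lambda>\gamma$ belong to the value group of $\K$. For
$\tau\in\K^r$ with all $v(\tau_i)\ge\lambda$, the series
$y_j(\tau):=(TX_j)(x^q)$ converge and define a point
$y(\tau)\in V(\K)$ with $v(y_j(\tau)-x_j^q)\ge\lambda$. Hence
$\gamma(x,y(\tau))=\gamma$ and
$v(\tilde P_i(x,y(\tau)))\ge\min\{\pi,\lambda\}$. By (\ref{eq:aux}),
$$v\big(Q(x,y(\tau))\big)\ge N\min\{\pi,\lambda\}-NK\gamma.$$
The coefficient of $\tau^\alpha$ in $Q(x,y(\tau))$ is $Q_\alpha(x)$.
The non--archimedean Cauchy inequality therefore gives
$$v\big(Q_\alpha(x)\big)+NK\gamma\ge N\min\{\pi,\lambda\}-\mu\lambda.$$
Let $\lambda$ decrease to $\pi$, or tend to infinity if $\pi=\infty$.
This proves (\ref{eq:claim}).

Choose $z\in V(k)$ with $S(z)\ne0$. By (\ref{eq:claim}), some
$g_i(z)$ is nonzero, say $g_1(z)$. The $r-1$ equations
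$g_1(z)g_i=g_i(z)g_1$ $(2\le i\le r)$ hold on an irreducible curve
$C\subset V$ through $z$. Neither $S$ nor $g_1$ vanishes on $C$, and
on $C$ every $g_i$ is a constant multiple of $g_1$. We apply
(\ref{eq:claim}) to the generic point of $C$ at each place of $k(C)$,
and we add the results. This gives
$\deg S\cdot\deg C\ge(N-\mu)\deg g_1\cdot\deg C$. As
$\deg g_1\ge q\beta$,
$$a_Q+q(b_Q+2D\mu)+NKe\ge(N-\mu)q\beta.$$
Now use Proposition \ref{prop:aux}, Lemma \ref{lem:zero} and the
inequality $\beta+2D+1\le2b$ to obtain
$$\frac{qN}2\le NKe+a_Q+q\mu(\beta+2D)\le NKe+4bcwN.$$
Since $K=4rw$ and $bcw=\nu^{14}w^9$, the theorem follows.
\end{proof}

\section{The width of a complete intersection}\label{sec:width}

In this section $V$ is an absolutely irreducible complete
intersection, $F_1,\dots,F_{n-r}$ generate its ideal, and
$C_V\subset\A^{n+1}$ is its affine cone. The parameters fixed in
Section \ref{sec:curves} are no longer in force.

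For a nonzero multihomogeneous form $P$ on a power $V^m$, let
$\deg P$ be its total degree and let $\ord P$ be its multiplicity at
a general point $(x,\dots,x)$ of the diagonal. We first show that a
large width produces forms for which $\ord P/\deg P$ is large.

\begin{proposition}\label{prop:diagonal}
Let $\omega\ge1$ be an integer such that $\ord P\le\omega\deg P$ for
every nonzero multihomogeneous form $P$ on $V^{n+1}$. Then
$$w(V)\le3Dn^2(n+1)^2\omega^2.$$
\end{proposition}
\begin{proof}
Put $\ell:=3Dn^2(n+1)\omega$ and suppose that
$w(V)>\omega(n+1)\ell$. Then there is $e\ge1$ such that, with
$b:=\ell e$ and $m:=\omega(n+1)b+1$, the space $\mathcal U(e,m)$
contains a nonzero form. Its multiples show that $u(b,m)\ge h(b-e)$.
By Lemma \ref{lem:hilbert},
$$\rho:=h(b)-u(b,m)\le\big(1-(1-1/\ell)^n\big)h(b)\le nh(b)/\ell.$$
Choose a set $\mathcal S$ of $\rho$ multi--indices $\alpha$ with
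$|\alpha|<m$ such that the functionals $f\mapsto T_\alpha f(\xi)$,
$\alpha\in\mathcal S$, define $\mathcal U(b,m)$. On
$P\in R_b^{\otimes(n+1)}$ we impose the conditions
$$\big((1\otimes T_{\alpha_1}\otimes\dots\otimes T_{\alpha_n})P\big)
(X,\dots,X)=0\qquad(\alpha_1,\dots,\alpha_n\in\mathcal S).$$
Each of them is an identity between forms of degree at most
$\lambda b$, where $\lambda:=(n+1)(1+2Dn\omega)<\ell/n$. The number
of linear equations over $k$ is thus at most
$$\rho^nh(\lambda b)\le(n\lambda/\ell)^nh(b)^{n+1}<h(b)^{n+1}.$$
So there is a nonzero solution $P$. By the choice of $\mathcal S$, it
satisfies the same conditions for all $\alpha_i$ with $|\alpha_i|<m$.
Hence $\ord P\ge m>\omega\deg P$, a contradiction.
\end{proof}

\subsection{Jet schemes}
For a scheme $Y$ over $k$, we denote by $\mathcal J_m(Y)$ the scheme
of morphisms $\mathrm{Spec}\,k[u]/(u^m)\to Y$. Thus
$\mathcal J_1(Y)=Y$, and $\mathcal J_2(Y)$ is the tangent scheme. The
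{\em center} of a jet is its value at $u=0$. We bound $\ord P$ by
letting $m$ points collide along an arc.

\begin{lemma}\label{lem:collide}
Let $C$ be an affine cone such that $C$ and $\mathcal J_m(C)$ are
integral, and let $P$ be a nonzero homogeneous function of degree $e$
on $C^m$. Then $P$ has multiplicity at most $(m-1)e$ at a general
point of the diagonal.
\end{lemma}
\begin{proof}
Fix distinct $c_1,\dots,c_m\in k$ and put
$\Pi(u):=\prod_i(u-c_i\epsilon)$, where $\epsilon$ is an
indeterminate. Let $z(u):=\sum_{j<m}z_ju^j$, where the $z_j$ are
vectors of indeterminates. Let $\mathcal A$ be the quotient of
$k[\epsilon,z_0,\dots,z_{m-1}]$ by the relations which express that
$z(u)$ satisfies the equations of $C$ modulo $\Pi(u)$. Then
$\mathcal A/(\epsilon)$ is the coordinate ring of $\mathcal J_m(C)$.
By interpolation, $\mathcal A/(\epsilon-1)$ is that of $C^m$. The
ring $\mathcal A$ is bigraded, with $z_j$ in bidegree $(1,j)$ and
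$\epsilon$ in bidegree $(0,-1)$.

The element
$\tilde P:=P(z(c_1\epsilon),\dots,z(c_m\epsilon))$ has bidegree
$(e,0)$, and it is nonzero because it specializes to $P$ at
$\epsilon=1$. The component of $\mathcal A$ of bidegree $(e,j)$ is
zero for $j>(m-1)e$. Hence $\tilde P=\epsilon^jP'$ with $j\le(m-1)e$
and $P'\notin\epsilon\mathcal A$.

Since $\mathcal J_m(C)$ is integral, $P'$ is nonzero at some jet
centered at a smooth point $x$ of $C$. Extend this jet to a formal
arc $\varphi(u)$ on $C$. The remainder of $\varphi(u)$ modulo
$\Pi(u)$ defines a homomorphism $\mathcal A\to k[[\epsilon]]$ which
sends $P'$ to a unit. Thus
$P(\varphi(c_1\epsilon),\dots,\varphi(c_m\epsilon))$ has order
exactly $j$, and $P$ has multiplicity at most $j$ at $(x,\dots,x)$.
The lemma follows by semicontinuity.
\end{proof}

We use the following criterion: {\em a normal local complete
intersection $Y$ of dimension $d$ over $k$ has canonical
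singularities if and only if, for every $m\ge1$, the jets in
$\mathcal J_m(Y)$ centered in the singular locus form a set of
dimension less than $md$}. It is proved in \cite{Mustata01} in
characteristic zero. In arbitrary characteristic it follows from the
jet formula for minimal Mather--Jacobian log discrepancies in
\cite{IsRe15}, since these are the usual log discrepancies on a local
complete intersection (see also \cite[\S2]{Ishii17}).

The scheme $\mathcal J_m(C_V)$ is defined by $m(n-r)$ forms in
$m(n+1)$ variables, so all its components have dimension at least
$m(r+1)$. Its part over the smooth locus of $C_V$ is smooth and
irreducible of that dimension. Suppose that
\begin{equation}\label{eq:jets}
\dim\{\text{jets in $\mathcal J_m(C_V)$ centered in
$\mathrm{Sing}\,C_V$}\}<m(r+1).
\end{equation}
Then $\mathcal J_m(C_V)$ is an irreducible and generically smooth
complete intersection, and hence it is integral.

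\begin{theorem}\label{th:width fano}
If $V$ has canonical singularities and $\sum d_i\le n$, then
$w(V)\le4n^7$.
\end{theorem}
\begin{proof}
We prove (\ref{eq:jets}) by induction on $m$, the case $m=1$ being
clear. Away from the vertex, $C_V$ is locally the product of $V$ and
a punctured line, and the criterion applies. A jet centered at the
vertex is $u\,z(u)$, where $z\in\mathcal J_{m-1}(\A^{n+1})$ and the
coefficient of $u^j$ in $F_i(z)$ is zero for $j<m-d_i$. These
equations are among those of $\mathcal J_{m-1}(C_V)$, which form a
homogeneous regular sequence by induction. Hence the jets centered at
the vertex have dimension at most
$$(m-1)(n+1)-\sum_i(m-d_i)=m(r+1)-\Big(n+1-\sum_id_i\Big)<m(r+1).$$

By Lemma \ref{lem:collide} with $m=n+1$, Proposition
\ref{prop:diagonal} applies with $\omega=n$. As $D\le n-1$, we obtain
$w(V)\le3(n-1)(n+1)^2n^4\le4n^7$.
\end{proof}

\begin{theorem}\label{th:width large}
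Suppose that $r\ge n/2$ and that $V$ satisfies the condition on the
Jacobian matrix of Theorem \ref{th:large}. Let
$l:=\lceil\log_2(n+1)\rceil$. Then $w(V)\le(2D+1)^{6l}$.
\end{theorem}
\begin{proof}
The condition on the Jacobian matrix gives (\ref{eq:jets}) for $m=2$
away from the vertex. The tangent space at the vertex has dimension
$n+1<2(r+1)$. Thus $\mathcal J_2(C_V)$ is integral, and so is
$\mathcal J_2(C_V^m)=\mathcal J_2(C_V)^m$ for every $m$.

Let $P$ be a nonzero multihomogeneous form of degree $e$ on
$V^m\times V^m$. By Lemma \ref{lem:collide}, applied to two copies of
the cone $C_V^m$, it vanishes to order at most $e$ along the diagonal
$V^m$. We can therefore apply operators $T_{\alpha_i}$ with
$\sum|\alpha_i|\le e$ to the last $m$ factors and restrict to this
diagonal, so as to obtain a nonzero form $P'$ on $V^m$. It satisfies
$\deg P'\le(2D+1)e$ and $\ord P\le\ord P'+e$.

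A nonzero form on $V$ itself has $\ord=0$. By induction, every
nonzero multihomogeneous form on $V^{2^l}$, and hence on $V^{n+1}$,
satisfies
$$\ord P\le\deg P\sum_{j<l}(2D+1)^j\le\omega\deg P,\qquad
\omega:=(2D+1)^l.$$
As $l\ge2$, we have $3D\le\omega$ and $n(n+1)\le4^l\le\omega^{3/2}$.
Proposition \ref{prop:diagonal} now gives $w(V)\le\omega^6$.
\end{proof}

\section{Existence of smooth $\fq$--rational points}
\label{sec:existence}

We now deduce the theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{th:general}]
Let $e:=\lfloor q/(50rw)\rfloor$. If $|\sm(\fq)|<h(e)$, some nonzero
$G\in R_e$ vanishes on $\sm(\fq)$. As $J$ vanishes on the singular
locus, $GJ$ vanishes on $V(\fq)$. Theorem \ref{th:dense} then gives
$$q\le8rw(e+D)+0.8\,q\le0.96\,q+8rwD<q,$$
which is absurd. Therefore
$$|\sm(\fq)|\ge h(e)\ge\binom{e+r}{r}\ge\Big(\frac{q}{50r^2w}\Big)^r.$$

Suppose now that two general points of $V$ lie on an irreducible
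curve in $V$ of degree at most $w$. For a general $x\in U(k)$, such
curves through $x$ cover a dense subset of $V$. A nonzero $f\in R_b$
is nonzero on one of them, so $\mult_xf\le wb$ by the B\'ezout
theorem. Thus $w(V)\le w$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fano}]
A normal complete intersection of positive dimension is absolutely
irreducible. By Theorem \ref{th:width fano}, we may apply Theorem
\ref{th:general} with $w=4n^7$. It remains to note that
$10^{15}(2n)^{14}(4n^7)^9\le(3n)^{77}$ and $50r^2w\le200n^9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:large}]
The condition for $j=1$ implies that $V$ is normal, and thus
absolutely irreducible. Let
$\omega:=(2D+1)^{\lceil\log_2(n+1)\rceil}$. By Theorem
\ref{th:width large}, we may take $w=\omega^6$ in Theorem
\ref{th:general}. Since $\omega\ge9$ and $\omega\ge n+D$, we have
$10^{15}(n+D)^{14}w^9\le\omega^{16+14+54}=\omega^{84}$. Finally, for
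canonical singularities the condition on the Jacobian matrix is the
case $m=2$ of the criterion in Section \ref{sec:width}.
\end{proof}

\subsection{Three examples}\label{sec:examples}
The first example shows that normality is not enough. Let $q$ be odd
and $t:=\lfloor\log_2(q+1)\rfloor+1$. Choose pairwise nonproportional
irreducible quadratic forms $g_1,\dots,g_t\in\fq[X_0,X_1]$. Scale
them in turn, so that $g_i$ is a nonsquare at no fewer than half of
the points of $\Pp^1(\fq)$ where $g_1,\dots,g_{i-1}$ are all squares.
The equations $Y_i^2=g_i$ then define a smooth complete intersection
curve in $\Pp^{t+1}$ without rational points. The cone over it in
$\Pp^{2t}$ is a normal complete intersection with $\sum d_i=n=2t$. It
has no smooth rational point, although $q\ge2^{n/2-1}-1$. The curve
itself shows that Theorem \ref{th:large} needs a hypothesis on the
dimension.

The other two examples have equations
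$$\phi(Y_i,Z_i)=g_i(X)\qquad(1\le i\le t),$$
where $\phi$ is a binary quadratic form with distinct roots and the
$g_i$ are nonzero quadratic forms in further variables $X$. Over $k$
we may assume that $\phi=YZ$. Every fiber of the multiplication map
$(k[u]/(u^m))^2\to k[u]/(u^m)$ has dimension $m$. Hence the jets of
the cone at whose center some $g_i$ vanishes have dimension less than
$m(r+1)$, while the remaining jets form a smooth irreducible variety.
So these equations define complete intersections with canonical
singularities and $\sum d_i\le n$.

Take $\phi$ irreducible over $\fq$ and $t=q+1$, and let the $g_i$ be
the squares of $q+1$ pairwise nonproportional linear forms in
$\fq[X_0,X_1]$. At any rational point some $g_i$ vanishes. Then
$Y_i=Z_i=0$, and the gradient of the $i$th equation is zero. Thus
there is no smooth rational point, while $q=(n-3)/2$.

Finally, take $\phi=YZ$ and $g_i=X_0^2$, so that $n=2t$ and $r=t$.
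The hyperplane $X_0=0$ contains at least $2^t(q-1)^{t-1}$ smooth
rational points. Hence $|\sm(\fq)|/p_r$ is exponentially large in $t$
when $q>t$ is bounded by a fixed power of $t$.

\subsection{Systems of quadratic forms}
For quadrics, the hypothesis of Theorem \ref{th:fano} follows from a
condition of linear algebra.

\begin{corollary}\label{cor:quadrics}
Let $q\ge(3n)^{77}$ be odd and let $F_1,\dots,F_t$ be quadratic forms
over $\fq$ in $n+1$ variables. Suppose that, for every linear
subspace $L\subset k^{n+1}$, the space of $\lambda\in k^t$ such that
$\sum\lambda_iF_i$ vanishes on $L$ is either zero or of dimension
less than $\frac12\codim L$. Then $F_1,\dots,F_t$ have a nonsingular
common zero over $\fq$.
\end{corollary}
\begin{proof}
The hypothesis implies that $2t\le n$ and that the forms are linearly
independent. Let $C$ be the affine scheme that they define. We count
the points of $\mathcal J_m(C)$ by exponential sums, as in
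\cite{GlHa24}, and we use the tangent space argument of \cite{HB10}.

For $\lambda\in(k[u]/(u^m))^t$, let $B_\lambda$ be the symmetric
matrix of $\sum\lambda_iF_i$. For $0\le j\le m$, let
$\rho_j(\lambda)$ be its rank as a $k$--linear map on
$(k[u]/(u^j))^{n+1}$. Over an extension of $\fq$ with $q'$ elements,
orthogonality of characters and the evaluation of Gauss sums give
\begin{equation}\label{eq:gauss}
\bigg|\frac{|\mathcal J_m(C)(\F_{q'})|}{(q')^{m(n+1-t)}}-1\bigg|
\le\sum_{\lambda\ne0}(q')^{-\rho_m(\lambda)/2},
\end{equation}
where $\lambda$ has coefficients in $\F_{q'}$.

Stratify the nonzero $\lambda$ by the values of
$\rho_1,\dots,\rho_m$. Let $\lambda$ be a smooth point of an
irreducible component $\Sigma$ of a stratum. Let $L_j$ be the space
of centers of the solutions of $B_\lambda z\equiv0\bmod u^j$. It has
codimension $\rho_j-\rho_{j-1}$. These solutions form a vector bundle
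on $\Sigma$. Differentiating, we see that each tangent vector $\mu$
to $\Sigma$ at $\lambda$ satisfies $z^{T}B_\mu z\equiv0\bmod u^j$ for
every solution $z$. If $\mu\equiv u^{j-1}\mu_0\bmod u^j$, the form
corresponding to $\mu_0$ therefore vanishes on $L_j$. Filtering the
tangent space by the order in $u$, and using the hypothesis and
$\rho_m>0$, we get $\dim\Sigma<\rho_m/2$.

The right--hand side of (\ref{eq:gauss}) thus tends to $0$ as
$q'\to\infty$. Every component of $\mathcal J_m(C)$ has dimension at
least $m(n+1-t)$, so by \cite{LaWe54} this scheme is irreducible of
that dimension. The cases $m=1,2$ show that the forms define a normal
complete intersection. By the criterion of Section \ref{sec:width}
its singularities are canonical, and Theorem \ref{th:fano} applies.
\end{proof}

D. R. Heath--Brown \cite{HB10} obtained nonsingular zeros for
$q\ge(2t)^t$ under the analogous hypothesis on subspaces defined over
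$\fq$, and deduced Artin's conjecture for $t$ quadratic forms over
$p$--adic fields with such residue fields. Corollary
\ref{cor:quadrics} has a polynomial bound but needs the hypothesis
over $k$. It therefore does not give Artin's conjecture in a
polynomial range, and we leave that question open.

\end{document}
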